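\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsbsy,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfg{{\mathbf g}}
\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfF{{\mathbf F}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\bflam{{\boldsymbol\lambda}}
\def\calB{{\mathcal B}}\def\calC{{\mathcal C}}\def\calZ{{\mathcal Z}}
\def\dbF{{\mathbb F}}\def\dbZ{{\mathbb Z}}
\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\def\le{\leqslant} \def\ge{\geqslant}

\begin{document}
\title[Artin's problem for diagonal systems]{The order of growth in Artin's problem\\ for diagonal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We show that $r$ diagonal forms of arbitrary degrees not exceeding $d$ have a common non-trivial $p$-adic zero once the number of variables exceeds $900d^5p^{d/(p-1)}r$, and that for $r\ge d$ this is best possible up to a factor polynomial in $d$. When the degrees are odd, more than $6d^2r$ variables suffice, and a number of variables linear in $r$ yields a zero in integers.\end{abstract}
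\maketitle

\section{Introduction} Artin's Conjecture (AC) predicts that forms of degrees $d_1,\ldots,d_r$ over $\dbQ_p$ have a common non-trivial zero as soon as they involve more than $d_1^2+\ldots+d_r^2$ variables. The prediction is correct for given degrees and large $p$ (see \cite{AK1965}), and incorrect for given $p$ and suitable degrees (see \cite{AK1981,LM1983,Ter1966}). Much attention has been paid to the diagonal systems
\begin{equation}\label{1.1}
F_i(\bfx)=a_{i1}x_1^{d_i}+\ldots+a_{is}x_s^{d_i}=0\quad (1\le i\le r).
\end{equation}
Davenport and Lewis \cite{DL1963} confirmed AC for one such equation. The work of Lewis and Montgomery \cite{LM1983} shows that exponentially many variables may be required when many different degrees occur, and Wooley \cite{Woo2015} showed that AC fails for diagonal systems for every $r\ge 2$. The purpose of this paper is to determine the extent of the failure.

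Let $w_p(d,r)$ denote the largest $s$ for which some system (\ref{1.1}), with $a_{ij}\in\dbQ_p$ and $1\le d_i\le d$, has only the trivial solution in $\dbQ_p$. Degrees may be repeated, and no condition is imposed on the coefficients.

\begin{theorem}\label{theorem1.1}
For every prime $p$ and all natural numbers $d$ and $r$, one has
$$w_p(d,r)\le 900\,d^5p^{d/(p-1)}r.$$
When $r\ge d$, one has also $w_p(d,r)\ge \frac18 d^{-2}p^{d/(p-1)}r$.
\end{theorem}

Thus AC predicts the correct order of growth in $r$ at every prime, while the true dependence on the degree is $p^{d/(p-1)}d^{O(1)}$. In particular, when $r\ge d\ge 2$, the number of variables needed for solubility at all primes is $2^dd^{O(1)}r$.

Most earlier upper bounds concern forms of a single degree $k$. There, refining the work of Davenport and Lewis \cite{DL1969}, Low, Pitman and Wolff \cite{LPW1988} obtained a bound of order $rk^3\log(rk)$ (see also \cite{BG1999}). For distinct degrees, Knapp \cite{Kna2007a,Kna2007b} has treated pairs of forms, and primes that are not too small in terms of the degrees. In general one may dispose of the degrees one after another. The corresponding bounds are then multiplied together, and the outcome can be as large as $r^d$ in order of magnitude. The lower bound in Theorem \ref{theorem1.1} is a variant of known constructions \cite{Ark1984,LM1983}, and the substance of the theorem lies in the upper bound.

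Wooley \cite{Woo2015} raised the possibility that AC holds for diagonal systems of odd degree. We show that the exponential growth does disappear in this case.

\begin{theorem}\label{theorem1.2}
Suppose that $d_1,\ldots,d_r$ are odd and at most $d$, and that $s>6d(d_1+\ldots+d_r)$. Then every system (\ref{1.1}) over $\dbQ_p$ has a non-trivial solution in $\dbQ_p$.
\end{theorem}

This is within a constant factor of AC when the degrees are of comparable size, but it falls short of AC itself. Every form is equivalent to a diagonal form together with linear equations (see \cite[\S2]{BR2019}), so the exact conjecture for these systems would contain AC for all forms of odd degree.

The proof of Theorem \ref{theorem1.1} supplies non-singular solutions, and so can be combined with the circle method. We obtain a form of Birch's theorem for diagonal systems in which the dependence on $r$ is best possible.

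\begin{theorem}\label{theorem1.3}
For each $d$ there is a number $C(d)$ with the following property. If $d_1,\ldots,d_r$ are odd and at most $d$, the $a_{ij}$ are integers, and $s>C(d)r$, then (\ref{1.1}) has a non-trivial solution in integers.
\end{theorem}

Our argument starts with a normalisation in the spirit of \cite{DL1969,LPW1988}. It involves two lattices, generated respectively by the values and by the derivatives of the summands in (\ref{1.1}). The gap between these lattices accounts for the factor $p^{d/(p-1)}$, and by normalising both at once we avoid squaring this factor in Hensel's lemma. There remain congruences to a modulus $Q$ of about this size, and these must be solved with $O(Qr)$ variables.

For a prime modulus and linear congruences in variables restricted to $\{0,1\}$, that task is the additive basis conjecture of \cite{JLPT1992}. Bounds with an additional factor $\log r$ were given in \cite{ALM1991,LMP2008}. The conjecture was established for $p=3$ by Yu \cite{Yu2025}, and recently in general by Keevash \cite{Kee2026} and by Zhou. We need versions for prime power moduli and for equations of unequal degree, and we prove these in \S\S2 and 3. The passage to a polynomial identity comes from \cite{ALM1991}. Statements of freeness in low degree, and general subspaces of large minimal support, are used in \cite{Yu2025}.

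To state the conclusion underlying Theorems \ref{theorem1.1} and \ref{theorem1.3}, we require some notation. Let $V$ be the space of $r$-tuples over the ground field, and let $V_k$ be the span of those coordinate vectors whose index $i$ satisfies $d_i=k$. Let $\bfa_{jk}$ be the component in $V_k$ of $(a_{1j},\ldots,a_{rj})$. Then (\ref{1.1}) reads
$$\gamma_1(x_1)+\ldots+\gamma_s(x_s)=0,\quad\text{where}\quad \gamma_j(x)=\sum_{k=1}^d\bfa_{jk}x^k.$$
For a subspace $V'$ of $V$, let $J(V')$ be the set of indices $j$ such that $\bfa_{jk}\in V'$ for every $k$. We call the system {\it $\Lambda$-robust} if $r\ge 1$ and every proper subspace $V'$ satisfies $s-|J(V')|>\Lambda\dim(V/V')$.

\begin{theorem}\label{theorem1.4}
Suppose that $\Lambda\ge 900\,d^5p^{d/(p-1)}$. Then every $\Lambda$-robust system (\ref{1.1}) over $\dbQ_p$, of degrees at most $d$, has a non-zero solution at which its Jacobian matrix has rank $r$.
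\end{theorem}

Given any system with $s>\Lambda r$, choose $V'$ of least dimension subject to $|J(V')|>\Lambda\dim V'$. If $V'=0$, then some variable is absent from (\ref{1.1}), and there is an obvious solution. Otherwise $V'$ is spanned by the vectors $\bfa_{jk}$ with $j\in J(V')$, and so is the direct sum of the spaces $V'\cap V_k$. On putting $x_j=0$ for $j\notin J(V')$ and choosing bases of these spaces, we obtain a diagonal system whose degrees are amongst the $d_i$. The minimality of $V'$ shows that this system is $\Lambda$-robust. The upper bound in Theorem \ref{theorem1.1} is therefore a consequence of Theorem \ref{theorem1.4}.

We write $[\theta]$ for the integer part of $\theta$, and $\ord$ for the $p$-adic valuation. The algebraic closure of $\dbF_p$ is denoted by $\dbF$.

\section{Modules that are free in low degree}
By a {\it truncated algebra} we mean a graded algebra
$$B=\dbF[z_1,\ldots,z_n]/(z_1^p,\ldots,z_n^p)$$
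in which each $z_i$ has positive degree. We write $B_+$ for its maximal ideal, and put
$$\omega_B=(z_1\cdots z_n)^{p-1}\quad\text{and}\quad h(B)=\deg\omega_B.$$
Every element of $B_+$ has $p$-th power zero. Hence any homogeneous elements that yield a basis of $B_+/B_+^2$ may serve as the $z_i$. For such an element $z$, we write $\dbF[z]$ for the subalgebra of dimension $p$ that it generates.

Let $X$ be a graded $B$-module of finite dimension. We measure its freeness in two ways. Let $\mu_B(X)$ be the supremum of the integers $T$ for which $X$ is the direct sum of a free module and a module vanishing in degrees less than $T$. Let $\tau_B(X)$ be the least degree in which $\Tor_1^B(X,\dbF)$ is non-zero. This is the least degree of a relation in a minimal free resolution, so that every $\Tor_i^B(X,\dbF)$ with $i\ge 1$ vanishes in degrees less than $\tau_B(X)$. Both quantities are infinite when $X$ is free.

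The algebra $B$ is self-injective, and its socle is spanned by $\omega_B$. Thus $X$ is the direct sum of a free module and a module annihilated by $\omega_B$. It follows that $\mu_B(X)$ is the least degree in which the map
\begin{equation}\label{2.1}
\omega_B:X/B_+X\longrightarrow X
\end{equation}
has non-zero kernel, and also that
\begin{equation}\label{2.2}
\mu_B(X)\le\tau_B(X)\le\mu_B(X)+h(B).
\end{equation}
When $w$ is one of the generators $z_i$, change of rings gives an exact sequence
$$\Tor_1^{\dbF[w]}(X,\dbF)\to\Tor_1^B(X,\dbF)\to\Tor_1^{B/(w)}(X/wX,\dbF)\to 0,$$
whence
\begin{equation}\label{2.3}
\min\{\tau_{\dbF[w]}(X),\tau_{B/(w)}(X/wX)\}\le\tau_B(X)\le\tau_{B/(w)}(X/wX).
\end{equation}

Our first task is to establish a graded version of Dade's lemma \cite{Dad1978}. We begin with two generators.

\begin{lemma}\label{lemma2.1}
Let $B=\dbF[z,w]/(z^p,w^p)$, where $z$ and $w$ have degrees $e\ge f$. Suppose that $\tau_{\dbF[y]}(X)\ge T$ for $y=z$ and for $y=w$. When $e=f$, suppose that the same holds for $y=z+cw$ for every $c\in\dbF$. Then $\tau_B(X)\ge T-pf$.
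\end{lemma}

\begin{proof} We use the operators of Eisenbud \cite[\S1]{Eis1980}. Take a graded free resolution of $\dbF$ over $B$, lift its differential to a map $\partial$ over the polynomial ring, and write $\partial^2=z^p\zeta+w^p\xi$. Then $\zeta$ and $\xi$ induce maps
$$\zeta:\Tor_3^B(X,\dbF)_n\to\Tor_1^B(X,\dbF)_{n-pe},\qquad \xi:\Tor_3^B(X,\dbF)_n\to\Tor_1^B(X,\dbF)_{n-pf},$$
which depend neither on the resolution nor on the lifting.

Let $P_z$ be the periodic resolution of $\dbF$ over $\dbF[z]$, with differentials alternately $z$ and $z^{p-1}$, and define $P_w$ likewise. On the resolution $P_z\otimes P_w$, the operator $\xi$ shifts the second factor by two places. It is surjective, and its kernel is the tensor product of $P_z$ with the first two terms of $P_w$. After tensoring with $X$, this kernel becomes the mapping cone of multiplication by $w$ on $X\otimes_{\dbF[z]}P_z$. Since $\tau_{\dbF[z]}(X)\ge T$, the homology of the cone in places $2$ and $3$ vanishes in degrees less than $T$. The long exact sequence now shows that $\xi$ is bijective for $n<T$. By symmetry, so is $\zeta$.

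When $e>f$, it follows that $\Tor_1^B(X,\dbF)$ has the same dimension in degree $n-pf$ as in the smaller degree $n-pe$, whenever $n<T$. Its least non-zero degree is therefore at least $T-pf$.

When $e=f$, we have
$$\partial^2=(z+cw)^p\zeta+w^p(\xi-c^p\zeta).$$
The argument above, applied to the generators $z+cw$ and $w$, shows that $\xi-c^p\zeta$ is bijective for all $c\in\dbF$ and $n<T$. Hence the endomorphism $\xi\zeta^{-1}$ of $\Tor_1^B(X,\dbF)_{n-pf}$ has no eigenvalue, and this space is zero.
\end{proof}

\begin{lemma}\label{lemma2.2}
Let $B$ be a truncated algebra. Let $\calZ$ be a set of homogeneous elements of $B_+$ whose classes are precisely the non-zero homogeneous elements of $B_+/B_+^2$. If $\tau_{\dbF[z]}(X)\ge T$ for all $z\in\calZ$, then $\mu_B(X)\ge T-3h(B)$.
\end{lemma}

\begin{proof} In view of (\ref{2.2}), it suffices to show that
$$\tau_B(X)\ge T-p(\deg z_1+\ldots+\deg z_n).$$
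We use induction on $n$, the case $n=0$ being trivial. Choose $w\in\calZ$ of least degree $f$. Since $B_+^2$ vanishes in degree $f$, every non-zero element of this degree lies in $\calZ$. If the class of $z\in\calZ$ is independent of that of $w$, we may therefore apply Lemma \ref{lemma2.1} to the subalgebra generated by $z$ and $w$. By (\ref{2.3}), we obtain $\tau_{\dbF[z]}(X/wX)\ge T-pf$. The images of these elements $z$ form a set of the required kind for $B/(w)$. The inductive hypothesis for $X/wX$, together with the first inequality in (\ref{2.3}), completes the proof.
\end{proof}

\section{The solubility of congruences}
We treat two situations together. They are described by parameters $Q$, $m$, $D$ and $N$, as follows.
\begin{itemize}
\item[(A)] $Q>1$ is a power of $p$, and $m=2$, $D=1$, $N=112Q$.
\item[(B)] $p>2d$, and $Q=m=p$, $D=d$, $N=224d^2$.
\end{itemize}
Put $\sigma=(m-D)/2$ and $h_0=(Q-1)(1+\ldots+D)$. In both cases one has
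\begin{equation}\label{3.1}
\sigma N\ge 56h_0.
\end{equation}

Let $W=W_1\oplus\ldots\oplus W_D$ be a graded vector space of finite dimension over $\dbF$. Write $u^{[n]}$ for the $n$-th divided power of $u\in W$, and let $H(W)$ be the subalgebra of the divided power algebra generated by the $u^{[n]}$ with $n<Q$. This is a Hopf algebra, in which $u^{[n]}$ has coproduct $\sum_i u^{[i]}\otimes u^{[n-i]}$. If $u_1,\ldots,u_t$ is a homogeneous basis of $W$, then $H(W)$ is a truncated algebra on the generators $u_i^{[p^l]}$ with $p^l<Q$. Its socle is spanned by $u_1^{[Q-1]}\cdots u_t^{[Q-1]}$, which has degree
$$h(W)=(Q-1)\sum_{e=1}^D e\dim W_e.$$
When $W'$ is a graded subspace, the algebra $H(W)$ is free over $H(W')$, and its quotient by the ideal generated by $H(W')_+$ is $H(W/W')$. We abbreviate $\mu_{H(W)}(X)$ to $\mu(W,X)$.

\begin{lemma}\label{lemma3.1}
Let $W'$ be a proper graded subspace of $W$, and let $X$ be an $H(W)$-module. Suppose that $\mu(W'+\dbF u,X)\ge T$ for every homogeneous $u\in W\setminus W'$. Then $\mu(W,X)\ge T-3h(W/W')$.
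\end{lemma}

\begin{proof} Put $B=H(W/W')$ and $X'=X/H(W')_+X$. Let $\calZ$ consist of the elements $u^{[p^l]}$, where $u\in W/W'$ is non-zero and homogeneous and $p^l<Q$. Since
$$\Bigl(\sum_i c_iu_i\Bigr)^{[p^l]}\equiv\sum_i c_i^{p^l}u_i^{[p^l]}\pmod{B_+^2},$$
and either $D=1$ or $Q=p$, this set is of the kind required in Lemma \ref{lemma2.2}. The hypothesis shows that $\mu(\dbF u,X')\ge T$ for each such $u$, and hence that $\tau_{\dbF[z]}(X')\ge T$ for $z\in\calZ$. Thus $\mu_B(X')\ge T-3h(B)$. The hypothesis also shows that $\mu(W',X)\ge T$.

The map (\ref{2.1}) for $H(W)$ is the composite of the corresponding maps $X'/B_+X'\to X'$ and $X'\to X$. The first is injective in degrees less than $T-3h(B)$ and raises degrees by $h(B)$. The second is injective in degrees less than $T$. The lemma follows.
\end{proof}

Now fix a graded space $U=U_1\oplus\ldots\oplus U_D$, a finite set $E$, and linear forms $a_j:U\to\dbF$ for $j\in E$. The {\it support} of a subset of $U$ is the set of $j$ for which $a_j$ does not vanish on it. For $S\subseteq E$, put
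$$A_S=\bigotimes_{j\in S}\dbF[x_j]/(x_j^m),$$
where each $x_j$ has degree $1$. For $u\in U_e$, we let $u^{[n]}$ act on the $j$-th factor as multiplication by $(a_j(u)x_j^e)^n/n!$, interpreted as zero when $en\ge m$. Since $m\le p$, this makes each factor an $H(U)$-module. The coproduct then makes $A_S$ an $H(U)$-module.

\begin{lemma}\label{lemma3.2}
Suppose that $u\in U_e$ is non-zero, and that $a_j(u)\ne 0$ for all $j\in S$. Then $\mu(\dbF u,A_S)\ge\sigma|S|-h_0$.
\end{lemma}

\begin{proof} Put $B=H(\dbF u)$. The full divided power algebra on $u$ is free over $B$. Let $C_\lambda$ be its quotient by the span of the $u^{[n]}$ with $n>\lambda$, so that $\tau_B(C_\lambda)>e\lambda$. We use the filtration of tensor products familiar from the representation theory of $\mathrm{SL}_2$. In $C_\lambda\otimes C_1$, one has
$$u^{[n]}(1\otimes 1)=u^{[n]}\otimes 1+u^{[n-1]}\otimes u\quad\text{and}\quad u^{[n]}(1\otimes u)=u^{[n]}\otimes u.$$
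Thus $1\otimes 1$ generates a copy of $C_{\lambda+1}$. The quotient is generated by $1\otimes u$, and is a copy of $C_{\lambda-1}$ with degrees raised by $e$, where $C_{-1}=0$. By induction, the module $C_1^{\otimes n}$ has a filtration whose quotients are copies of $C_{n-2i}$ with degrees raised by $ei$, where $0\le i\le n/2$. Consequently $\tau_B(C_1^{\otimes n})>en/2$.

On sorting the powers of $x_j$ by their exponents modulo $e$, we see that $\dbF[x_j]/(x_j^m)$ is a direct sum of modules $C_\lambda$ with degrees raised by $b\ge 0$, where $\lambda<p$ and $b+e\lambda\ge m-e$. When $\lambda<p$, averaging over the symmetric group shows that $C_\lambda$ is a direct summand of $C_1^{\otimes\lambda}$. Hence $A_S$ is a direct sum of direct summands of modules $C_1^{\otimes n}$ with degrees raised by $b\ge 0$, where $b+en\ge(m-e)|S|$. It follows that $\tau_B(A_S)\ge\sigma|S|$, and we conclude by (\ref{2.2}).
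\end{proof}

The next lemma allows an element of small support to be adjoined without the loss incurred in Lemma \ref{lemma3.1}.

\begin{lemma}\label{lemma3.3}
Let $W'$ be a graded subspace of $U$, and let $u\notin W'$ be homogeneous. Suppose that $S\subseteq E'\subseteq E$, and that $a_j(u)=0$ for $j\in E'\setminus S$. Then
$$\mu(W'+\dbF u,A_{E'})\ge\min\{\mu(\dbF u,A_S),\,\mu(W',A_{E'\setminus S})\}.$$
\end{lemma}

\begin{proof} Put $B=H(\dbF u)$ and $H=H(W')\otimes B$. The ideal $B_+$ annihilates $A_{E'\setminus S}$. As an $H$-module, therefore, $A_{E'\setminus S}$ is the direct sum of copies of $H\otimes_B\dbF$, generated in non-negative degrees, and a module $Y$ vanishing in degrees less than $\mu(W',A_{E'\setminus S})$. The module $A_S\otimes Y$ vanishes in the same degrees. The tensor identity for Hopf algebras gives
$$A_S\otimes(H\otimes_B\dbF)\cong H\otimes_BA_S,$$
and this is the direct sum of a free module and a module vanishing in degrees less than $\mu(\dbF u,A_S)$. Since $A_{E'}=A_S\otimes A_{E'\setminus S}$, the lemma follows.
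\end{proof}

\begin{lemma}\label{lemma3.4}
Suppose that, for each $e$ and $n$, every subspace of $U_e$ of dimension $n$ has support of cardinality at least $Nn$. Then the socle of $H(U)$ does not annihilate $1\in A_E$.
\end{lemma}

\begin{proof} Put $n_i=2^iN$. The elements of $U_e$ whose support has fewer than $n_i$ members lie in finitely many subspaces, each of dimension less than $2^i$. Since $\dbF$ is infinite, some subspace of $U_e$ of codimension less than $2^i$ meets each of these only in $0$. On summing over $e$, we obtain a graded subspace $U^{(i)}$ with $h(U/U^{(i)})\le 2^ih_0$, in which the support of every non-zero homogeneous element has at least $n_i$ members.

We prove the following assertion by downward induction on $i\ge 0$. Suppose that $E'\subseteq E$ and $|E\setminus E'|\le n_i/2$. Let $W$ be a graded subspace of $U$ in which the support of every non-zero homogeneous element has at least $n_i/4$ members in $E'$. Then
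\begin{equation}\label{3.2}
\mu(W,A_{E'})\ge\sigma n_i/8.
\end{equation}
When $n_i>4|E|$, the hypothesis forces $W=0$, and every module is free. Assume then that the assertion holds for $i+1$, and put $W'=W\cap U^{(i+1)}$. The inductive hypothesis applies to $W'$ and any set $E''\subseteq E$ with $|E\setminus E''|\le n_i$, and gives
\begin{equation}\label{3.3}
\mu(W',A_{E''})\ge\sigma n_i/4.
\end{equation}
We may therefore suppose that $W'\ne W$.

Consider $u\in W_e\setminus W'$. Without altering $W'+\dbF u$, we may replace $u$ by an element of $u+W'_e$ whose support meets $E'$ in a set $S$ of least cardinality. If $|S|\ge n_i/2$, then the inductive hypothesis applies to $W'+\dbF u$ and $E'$, and yields $\mu(W'+\dbF u,A_{E'})\ge\sigma n_i/4$. Otherwise $n_i/4\le|S|<n_i/2$. In that case (\ref{3.3}) holds with $E''=E'\setminus S$, and we apply Lemmata \ref{lemma3.2} and \ref{lemma3.3}. In either case we find that
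$$\mu(W'+\dbF u,A_{E'})\ge\sigma n_i/4-h_0.$$
Since $h(W/W')\le 2^{i+1}h_0$, it follows from Lemma \ref{lemma3.1} and (\ref{3.1}) that
$$\mu(W,A_{E'})\ge\sigma n_i/4-7\cdot 2^ih_0\ge\sigma n_i/8.$$
This completes the induction.

We now take $i=0$, $W=U$ and $E'=E$ in (\ref{3.2}). Then $\mu(U,A_E)>0$, so that the map (\ref{2.1}) is injective in degree $0$.
\end{proof}

We can now record the conclusions concerning congruences that we shall need.

\begin{lemma}\label{lemma3.5}
{\rm (A)} Let $Q>1$ be a power of $p$. Suppose that the vectors $\bfg_j\in\dbZ_p^r$ $(j\in E)$ include $112Q$ disjoint bases modulo $p$. Then every $\bfb\in\dbZ_p^r$ is congruent modulo $Q$ to $\sum_{j\in S}\bfg_j$ for some $S\subseteq E$.

{\rm (B)} Let $p>2d$, and let $F_1,\ldots,F_r$ be diagonal forms over $\dbF_p$, of degrees at most $d$, in the variables $x_j$ $(j\in E)$. Suppose that, for each $k$, the vectors $\bfa_{jk}$ include $224d^2$ disjoint bases of $V_k$. Then the map $(F_1,\ldots,F_r):\dbF_p^E\to\dbF_p^r$ is surjective.
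\end{lemma}

\begin{proof} Let $U=\dbF^r$, with standard basis $u_1,\ldots,u_r$. In case (A), we give each $u_i$ degree $1$ and put $a_j(u_i)=g_{ji}$. In case (B), we give $u_i$ degree $d_i$ and put $a_j(u_i)=a_{ij}$. Each of the given bases contributes at least $n$ indices to the support of a subspace of $U_e$ of dimension $n$, so that Lemma \ref{lemma3.4} is applicable.

In case (A), Lucas' theorem shows that $\binom{n-1}{Q-1}$ is non-zero modulo $p$ only when $Q|n$. It therefore suffices to show that the function
$$\Phi(\bfx)=\prod_{i=1}^r\binom{\sum_jg_{ji}x_j-b_i-1}{Q-1}$$
does not vanish identically modulo $p$ on $\{0,1\}^E$. On this set, the $i$-th factor is the coefficient of $t^{Q-1}$ in
$$(1+t)^{-b_i-1}\prod_{j\in E}\bigl(1+x_j((1+t)^{g_{ji}}-1)\bigr).$$
This coefficient is a polynomial in $\bfx$ of degree at most $Q-1$. Its part of degree $Q-1$ is $\sum_{|S|=Q-1}\prod_{j\in S}g_{ji}x_j$, which is the element by which $u_i^{[Q-1]}$ acts on $A_E$. The relations $x_j^2=x_j$ lower degrees. Hence, in the multilinear polynomial representing $\Phi$ modulo $p$, the part of degree $r(Q-1)$ is $u_1^{[Q-1]}\cdots u_r^{[Q-1]}\cdot 1$. This is non-zero by Lemma \ref{lemma3.4}.

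In case (B), we consider instead $\prod_i\bigl(1-(F_i(\bfx)-b_i)^{p-1}\bigr)$, and reduce by means of the relations $x_j^p=x_j$. The part of degree $(p-1)(d_1+\ldots+d_r)$ is, up to sign, the image of $(F_1\cdots F_r)^{p-1}$ in $A_E$. This is again non-zero by Lemma \ref{lemma3.4}.
\end{proof}

\section{The proofs of Theorems \ref{theorem1.4} and \ref{theorem1.1}}
We now work in $V=\dbQ_p^r$. Let $\ell$ be the least integer with $p^\ell>d$, and put $\kappa=[(d-1)/(p-1)]$. When $p\le 2d$ we put $t=\ell+1$ and adopt the parameters (A) with $Q=p^{\kappa+t}$, so that $Q\le 4d^3p^{d/(p-1)}$. When $p>2d$ we put $t=1$ and adopt the parameters (B), so that again $Q=p^{\kappa+t}$. Since $\ell\le d$, in both cases the integer $\Lambda_0=d(2N\ell+2)$ satisfies
$$N+1\le\Lambda_0\le 900\,d^5p^{d/(p-1)}.$$

For a polynomial $g$ with coefficients in $V$, let $\langle g\rangle$ denote the $\dbZ_p$-module spanned by $g(\dbZ_p)$. Write $\Delta g(x)=g(x+1)-g(x)$. Newton's formula
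\begin{equation}\label{4.1}
g(x)=\sum_{i\ge 0}\binom{x}{i}\Delta^ig(0)
\end{equation}
shows that $\langle g\rangle$ is spanned by the vectors $\Delta^ig(0)$. If $g$ has degree at most $d$, it also shows that $d!$ times any coefficient of $g$ lies in $\langle g\rangle$.

\begin{lemma}\label{lemma4.1}
Let $g$ have degree at most $d$. Then $\langle g'\rangle\subseteq p^{1-\ell}\langle g\rangle$. If in addition $g(0)=0$, then $\langle g(p^\ell x)\rangle\subseteq p\langle g\rangle$ and $p^\kappa\langle g\rangle\subseteq\langle g'\rangle$.
\end{lemma}

\begin{proof} The first inclusion follows from the identity
$$g'=\log(1+\Delta)g=\sum_{i=1}^d(-1)^{i-1}\Delta^ig/i.$$
The second follows from (\ref{4.1}), since $p$ divides $\binom{p^\ell x}{i}$ for $x\in\dbZ_p$ and $1\le i<p^\ell$.

For the third, consider the power series with constant term $1$ whose $i$-th coefficient has order at least $-i/(p-1)$ for every $i$. These form a multiplicative group. Since $\ord(i+1)\le i/(p-1)$, this group contains $z^{-1}\log(1+z)$, and hence also its inverse $\sum_i c_iz^i$. Thus $\ord c_i\ge-\kappa$ for $i<d$. But $\Delta g=\sum_{i<d}c_i\Delta^ig'$, and $\langle g\rangle=\langle\Delta g\rangle$ when $g(0)=0$.
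\end{proof}

By a {\it lattice} we mean a free $\dbZ_p$-submodule of $V$ of rank $r$.

\begin{lemma}\label{lemma4.2}
Suppose that (\ref{1.1}) is $\Lambda_0$-robust. Then, after multiplying the variables by suitable powers of $p$, there are lattices $M$ and $L$ with $\langle\gamma_j\rangle\subseteq M$ and $\langle\gamma_j'\rangle\subseteq L$ for all $j$, and with the following properties.
\begin{itemize}
\item[(i)] If $M'\supseteq pM$ is a sublattice of $M$ of index $p^n$, then $\langle\gamma_j\rangle\not\subseteq M'$ for at least $2Nn$ indices $j$.
\item[(ii)] If $L'\supseteq pL$ is a sublattice of $L$ of index $p^n$, then $\langle\gamma_j'\rangle\not\subseteq L'$ for at least $2n$ indices $j$.
\end{itemize}
\end{lemma}

\begin{proof} We may suppose that the $a_{ij}$ lie in $\dbZ_p$. When $\Theta$ is a lattice of index $p^n$ in $\dbZ_p^r$, write $\ind\Theta=n$. Consider all choices of integers $m_j\ge 0$ and lattices $M,L\subseteq\dbZ_p^r$ for which the polynomials $g_j(x)=\gamma_j(p^{m_j}x)$ satisfy $\langle g_j\rangle\subseteq M$ and $\langle g_j'\rangle\subseteq L$. We claim that the integer
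$$\Psi=2N\ell\ind M+2\ind L-(m_1+\ldots+m_s)$$
is bounded above. In what follows, the constants $c_1,c_2,c_3$ depend only on the system and on $d$ and $p$.

Let $\pi\in\mathrm{GL}_r(\dbZ_p)$ and $1\le n\le r$. By robustness, there are at least $\Lambda_0n$ indices $j$ such that, for some $k$, one of the first $n$ coordinates of $\pi\bfa_{jk}$ is non-zero. By the compactness of $\mathrm{GL}_r(\dbZ_p)$, we may require that this coordinate have order at most $c_1$.

Let $\Theta$ be either $M$ or $L$, and choose $\pi$ so that $\pi\Theta=\bigoplus_ip^{b_i}\dbZ_p$ with $b_1\ge\ldots\ge b_r\ge 0$. We have $(d!)^2p^{km_j}\bfa_{jk}\in\Theta$ for all $j$ and $k$. For each $n$, therefore, at least $\Lambda_0n$ of the $m_j$ satisfy $dm_j\ge b_n-c_2$. On arranging the $m_j$ in decreasing order and summing them in blocks of length $\Lambda_0$, we obtain
$$m_1+\ldots+m_s\ge(\Lambda_0/d)\ind\Theta-c_3.$$
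Since $\Lambda_0/d=2N\ell+2$, it follows that $\Psi\le c_3$.

Make a choice that maximises $\Psi$. Given $M'$ as in (i), replace $M$ by $M'$, and increase $m_j$ by $\ell$ whenever $\langle g_j\rangle\not\subseteq M'$. The new choice is admissible by Lemma \ref{lemma4.1}. Since $\Psi$ cannot increase, at least $2Nn$ indices are affected. Given $L'$ as in (ii), we argue in the same way, increasing $m_j$ by $1$ whenever $\langle g_j'\rangle\not\subseteq L'$. This replaces $g_j'(x)$ by $pg_j'(px)$, whose values lie in $pL$.
\end{proof}

We turn to the proof of Theorem \ref{theorem1.4}, and normalise the system as in Lemma \ref{lemma4.2}. By property (i) and Nakayama's lemma, the modules $\langle\gamma_j\rangle$ span $M$. Hence Lemma \ref{lemma4.1} gives $p^\kappa M\subseteq L$, and so
\begin{equation}\label{4.2}
QM\subseteq p^tL.
\end{equation}

We divide the variables by means of Rado's theorem (see \cite[\S11.2]{Oxl2011}). This asserts that, given subsets $S_1,\ldots,S_s$ of a vector space, one can form a basis by taking at most one vector from each $S_j$, provided that for every $J\subseteq\{1,\ldots,s\}$ the span of $\bigcup_{j\in J}S_j$ has codimension at most $s-|J|$.

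Let $G_j=\gamma_j(\dbZ_p)$ in case (A), and $G_j=\{\bfa_{j1},\ldots,\bfa_{jd}\}$ in case (B). In either case $G_j$ spans $\langle\gamma_j\rangle$. In the space $(M/pM)^N\oplus L/pL$, let $S_j$ be the union of the images of $G_j$ in each of the first $N$ summands and the image of $\gamma_j'(\dbZ_p)$ in the last. Given $J$, suppose that the sets $G_j$ $(j\in J)$ span a subspace of $M/pM$ of codimension $n$, and that the sets $\gamma_j'(\dbZ_p)$ $(j\in J)$ span a subspace of $L/pL$ of codimension $n'$. Then Lemma \ref{lemma4.2} gives
$$s-|J|\ge\max\{2Nn,2n'\}\ge Nn+n',$$
as required. We thus obtain disjoint sets of indices $\calB$ and $\calC$, of cardinalities $Nr$ and $r$, with the following properties. There are vectors $\bfg_j\in G_j$ $(j\in\calB)$ that form $N$ disjoint bases of $M/pM$, and there are $\xi_j\in\dbZ_p$ such that the vectors $\gamma_j'(\xi_j)$ $(j\in\calC)$ form a basis of $L$.

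We claim that the sums $\sum_{j\in\calB}\gamma_j(x_j)$, with $x_j\in\dbZ_p$, represent every class of $M/QM$. In case (A) this follows from Lemma \ref{lemma3.5}(A), because $\gamma_j$ takes both of the values $0$ and $\bfg_j$. In case (B), the lattice $M$ is spanned by the $\bfa_{jk}$, and so is the direct sum of the modules $M\cap V_k$. With respect to bases of these modules the system is again diagonal, and Lemma \ref{lemma3.5}(B) applies to its reduction modulo $p$.

Next consider the polynomial map
$$\Omega(\bfy)=p^{-t}\sum_{j\in\calC}\bigl(\gamma_j(\xi_j+p^ty_j)-\gamma_j(\xi_j)\bigr)=\sum_{j\in\calC}\sum_{i=1}^dp^{t(i-1)}\frac{\gamma_j^{(i)}(\xi_j)}{i!}\,y_j^i.$$
By Lemma \ref{lemma4.1}, one has $\gamma_j^{(i)}(\xi_j)\in p^{(i-1)(1-\ell)}L$. Also, for $2\le i\le d$,
$$(i-1)(t+1-\ell)-\ord(i!)\ge 1.$$
Indeed, in case (A) we have $t+1-\ell=2$ and $\ord(i!)\le i-1$, while in case (B) we have $t=\ell=1$ and $p\nmid i!$. With respect to the basis $\gamma_j'(\xi_j)$ of $L$, the map $\Omega$ therefore has coefficients in $\dbZ_p$ and is congruent to the identity modulo $p$. By Hensel's lemma it maps $\dbZ_p^r$ onto $L$, and its Jacobian is everywhere invertible.

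Since $s>(N+1)r$, there is an index $j_0\notin\calB\cup\calC$. Put $x_{j_0}=1$, and put $x_j=0$ for the other indices outside $\calB\cup\calC$. Choose $x_j$ for $j\in\calB$ so that
$$\gamma_{j_0}(1)+\sum_{j\in\calB}\gamma_j(x_j)+\sum_{j\in\calC}\gamma_j(\xi_j)\in QM.$$
By (\ref{4.2}), the left hand side equals $-p^t\Omega(\bfy)$ for some $\bfy\in\dbZ_p^r$. On putting $x_j=\xi_j+p^ty_j$ for $j\in\calC$, we obtain a non-zero solution of (\ref{1.1}) at which the Jacobian matrix has rank $r$. This proves Theorem \ref{theorem1.4}, and with it the upper bound in Theorem \ref{theorem1.1}.

It remains to establish the lower bound. When $p>d+1$, one has $p^{d/(p-1)}\le d+1$, and the trivial estimate $w_p(d,r)\ge r$ suffices. Suppose then that $p\le d+1$, and put $n=[d/(p-1)]$. The characteristic function of $p\dbZ_p$ has the expansion
$$p^{-1}\sum_{\zeta^p=1}\zeta^x=\sum_{i\ge 0}c_i\binom{x}{i},\quad\text{where}\quad c_i=p^{-1}\sum_{\zeta^p=1}(\zeta-1)^i.$$
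The $c_i$ are integers, with $c_0=1$ and $\ord c_i\ge i/(p-1)-1$. In particular, one has $p^n|c_i$ for $i>d$. There is therefore a polynomial $g\in\dbQ[x]$ of degree at most $d$, with $g(0)=0$, that is congruent modulo $p^n$ to $1$ on the units of $\dbZ_p$ and to $0$ on $p\dbZ_p$. Now average $g(\eta x)$ over the $(p-1)$-th roots of unity $\eta\in\dbZ_p$. The result has the same properties, and is a linear combination of the powers $x^{(p-1)m}$ with $1\le m\le n$. Hence, in any solution over $\dbZ_p$ of the $n$ equations
$$x_1^{(p-1)m}+\ldots+x_s^{(p-1)m}=0\quad(1\le m\le n),$$
the number of coordinates that are units is divisible by $p^n$. When $s=p^n-1$, it follows by homogeneity that there is no non-trivial solution. We take $[r/n]$ copies of this system in disjoint sets of variables. When $r\ge d$, this gives
$$w_p(d,r)\ge[r/n](p^n-1)\ge\frac{r}{2d}\cdot\frac{p^{d/(p-1)}}{2p}\ge\frac{p^{d/(p-1)}r}{8d^2},$$
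and the proof of Theorem \ref{theorem1.1} is complete.

\section{The proof of Theorem \ref{theorem1.2}}
Here we construct a measure on $\dbZ_p$ for which all the relevant exponential integrals are positive. Let $\psi$ be the standard additive character of $\dbQ_p$, with kernel $\dbZ_p$. Put $\theta=p^{-1/(6d)}$, let $\nu_m$ be the Haar probability measure on $p^m\dbZ_p$, and define the probability measure
$$\nu=(1-\theta)\sum_{m=0}^\infty\theta^m\nu_m.$$

\begin{lemma}\label{lemma5.1}
If $g\in\dbQ_p[x]$ is an odd polynomial of degree at most $d$, then $\int\psi(g(x))\,{\rm d}\nu(x)>0$.
\end{lemma}

\begin{proof} We use Hua's estimate in the form given by Cochrane and Zheng \cite{CZ2001}. If $f\in\dbZ[x]$ has degree at most $d$ and is non-constant as a polynomial modulo $p$, then for $a\ge 1$ one has
$$\Bigl|\sum_{x=1}^{p^a}e^{2\pi if(x)/p^a}\Bigr|\le 4.41\,p^{a(1-1/d)}.$$

Since $g$ is odd, each integral $I_m=\int\psi(g(x))\,{\rm d}\nu_m(x)$ is real. Let $n\ge 0$ be least with $g(p^nx)\in\dbZ_p[x]$, so that $I_m=1$ for $m\ge n$. When $1\le l\le n$, some coefficient of $g(p^{n-l}x)$ has order at most $-l$, whence $|I_{n-l}|\le 5p^{-l/d}=5\theta^{6l}$. Therefore
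$$\theta^{-n}\sum_{m=0}^\infty\theta^mI_m\ge\sum_{m=0}^\infty\theta^m-\sum_{l=1}^\infty 5\theta^{5l}\ge 1,$$
because $5\theta^{5l}\le\theta^{5l-4}+\ldots+\theta^{5l}$.
\end{proof}

Suppose now that the $d_i$ are odd and, as we may, that the $a_{ij}$ lie in $\dbZ_p$. Let $X_n$ be the set of $\bfx\in\dbZ_p^s$ for which $p^{d_in}|F_i(\bfx)$ $(1\le i\le r)$. Detect these congruences with additive characters. By Lemma \ref{lemma5.1}, every character makes a positive contribution to the measure of $X_n$. On retaining only the trivial character, we find that
$$\nu^{\otimes s}(X_n)\ge p^{-n(d_1+\ldots+d_r)}.$$

If (\ref{1.1}) has no non-trivial solution, then by compactness there is an integer $c$ such that $\min_i\ord F_i(\bfy)\le c$ for every primitive $\bfy\in\dbZ_p^s$. By homogeneity, it follows that $X_n\subseteq(p^{n-c}\dbZ_p)^s$. But $p\theta>1$, and so $\nu(p^n\dbZ_p)=O(\theta^n)$. Thus $\nu^{\otimes s}(X_n)=O(p^{-ns/(6d)})$. On letting $n\to\infty$, we conclude that $s\le 6d(d_1+\ldots+d_r)$. This proves Theorem \ref{theorem1.2}.

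\section{The proof of Theorem \ref{theorem1.3}}
Write $e(z)=e^{2\pi iz}$, let $\|z\|$ denote the distance from $z$ to the nearest integer, and for $P\ge 1$ put
$$f(\bflam)=\sum_{|x|\le P}e(\lambda_1x+\ldots+\lambda_dx^d).$$
We use Weyl's inequality in the following form (see \cite[Proposition 4.3]{GT2012}). There is a number $c=c(d)$ such that, whenever $0<\delta\le\frac12$ and $|f(\bflam)|\ge\delta P$, some natural number $q\le\delta^{-c}$ satisfies
\begin{equation}\label{6.1}
\|q\lambda_k\|\le\delta^{-c}P^{-k}\quad(1\le k\le d).
\end{equation}
Let $\Phi_k(\lambda)$ be the supremum of $P^{-1}|f(\bflam)|$ subject to $\lambda_k=\lambda$. Then $\Phi_k\le 3$, and the set of $\lambda\in\dbR/\dbZ$ with $\Phi_k(\lambda)\ge\delta$ has measure at most $2\delta^{-2c}P^{-k}$. Fixing an integer $v>2c$, we deduce that
\begin{equation}\label{6.2}
\int_0^1\Phi_k(\lambda)^v\,{\rm d}\lambda\ll P^{-k}.
\end{equation}

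We take $C(d)=\Lambda=\max\{900\,d^52^d,v+1\}$. By the reduction described in \S1, we may suppose that the system has integer coefficients and is $\Lambda$-robust over $\dbQ$. It is then $\Lambda$-robust over each $\dbQ_p$, since those $\bfa_{jk}$ which lie in a given subspace span a subspace defined over $\dbQ$. As $p^{1/(p-1)}\le 2$, Theorem \ref{theorem1.4} supplies a non-singular $p$-adic solution for every $p$. From now on, implicit constants may depend on the system.

Apply Rado's theorem in $V^{v+1}$. We obtain disjoint sets of indices $\calB_0,\ldots,\calB_v$, and degrees $k(j)$, such that the vectors $\bfa_{j,k(j)}$ $(j\in\calB_l)$ form a basis of $\dbQ^r$ for each $l$. The sum of the $k(j)$ over $\calB_l$ is $K=d_1+\ldots+d_r$. Put
$$f_j(\bfalp)=f(\bfalp\cdot\bfa_{j1},\ldots,\bfalp\cdot\bfa_{jd}).$$
The number $\mathcal N(P)$ of integral solutions of (\ref{1.1}) with $|x_j|\le P$ is the integral of $f_1\cdots f_s$ over $(\dbR/\dbZ)^r$. For each $l$, the map $\bfalp\mapsto(\bfalp\cdot\bfa_{j,k(j)})_{j\in\calB_l}$ preserves Haar measure on this torus. Hence H\"older's inequality and (\ref{6.2}) give
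\begin{equation}\label{6.3}
\int\prod_{j\notin\calB_0}|f_j(\bfalp)|\,{\rm d}\bfalp\ll P^{s-r-K}.
\end{equation}

Let $\mathfrak M(R)$ be the union of the boxes $|\alpha_i-b_i/q|\le RP^{-d_i}$ $(1\le i\le r)$, where $q\le R$ and $(q,b_1,\ldots,b_r)=1$. Suppose that $|f_j(\bfalp)|\ge\delta P$ for every $j\in\calB_0$. Then (\ref{6.1}), with Cramer's rule applied in each degree separately, shows that $\bfalp\in\mathfrak M(R)$ provided that $R$ is large in terms of $\delta$ and the system. By (\ref{6.3}), the complement of $\mathfrak M(R)$ then contributes $O(\delta P^{s-K})$ to $\mathcal N(P)$.

Write $\bfF=(F_1,\ldots,F_r)$, and put
$$S(q,\bfb)=q^{-s}\sum_{\bfx\bmod q}e(\bfb\cdot\bfF(\bfx)/q),\qquad I(\bfbet)=\int_{[-1,1]^s}e(\bfbet\cdot\bfF(\bfx))\,{\rm d}\bfx.$$
For fixed $R$ and large $P$ the boxes are disjoint, and on each of them one has $f_1\cdots f_s=P^s(S(q,\bfb)I(\bfbet)+o(1))$, where $\beta_i=P^{d_i}(\alpha_i-b_i/q)$. By (\ref{6.3}), the integral of $|f_1\cdots f_s|$ is $O(P^{s-K})$. It follows that the singular series $\mathfrak S=\sum_{q,\bfb}S(q,\bfb)$ and the singular integral $\mathfrak J=\int_{\dbR^r}I(\bfbet)\,{\rm d}\bfbet$ converge absolutely. On letting first $P$ and then $R$ tend to infinity, we obtain
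$$\mathcal N(P)=(\mathfrak S\mathfrak J+o(1))P^{s-K}.$$

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities. Each of these is positive, owing to the existence of a non-singular solution, and so $\mathfrak S>0$.

For the singular integral we argue as does Schmidt \cite{Sch1985}. Since $I$ is integrable, the image under $\bfF$ of Lebesgue measure on $[-1,1]^s$ has a continuous density, whose value at $0$ is $\mathfrak J$. The degrees are odd, so the Borsuk--Ulam theorem shows that every subspace of $\dbR^s$ of dimension $r+1$ contains a non-zero solution of (\ref{1.1}). The cone of real solutions therefore has dimension at least $s-r$, and contains a smooth manifold of dimension $s-r$ inside $(-1,1)^s$. The $\varepsilon$-neighbourhood of this manifold in the cube has measure $\gg\varepsilon^r$, and on it one has $|\bfF|\ll\varepsilon$. Hence $\mathfrak J>0$.

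Finally, we have $s>\Lambda r>K$, so that $\mathcal N(P)\to\infty$. This completes the proof of Theorem \ref{theorem1.3}.

\begin{thebibliography}{99}

\bibitem{ALM1991} N. Alon, N. Linial and R. Meshulam, \emph{Additive bases of vector spaces over prime fields}, J. Combin. Theory Ser. A \textbf{57} (1991), 203--210.

\bibitem{Ark1984} G. I. Arkhipov, \emph{On the Hilbert--Kamke problem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 3--52.

\bibitem{AK1981} G. I. Arkhipov and A. A. Karatsuba, \emph{Local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 948--961.

\bibitem{AK1965} J. Ax and S. Kochen, \emph{Diophantine problems over local fields, I}, Amer. J. Math. \textbf{87} (1965), 605--630.

\bibitem{BG1999} J. Br\"udern and H. Godinho, \emph{On Artin's conjecture, I: systems of diagonal forms}, Bull. London Math. Soc. \textbf{31} (1999), 305--313.

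\bibitem{BR2019} J. Br\"udern and O. Robert, \emph{On Artin's conjecture: linear slices of diagonal hypersurfaces}, arXiv:1806.05039.

\bibitem{CZ2001} T. Cochrane and Z. Zheng, \emph{On upper bounds of Chalk and Hua for exponential sums}, Proc. Amer. Math. Soc. \textbf{129} (2001), 2505--2516.

\bibitem{Dad1978} E. C. Dade, \emph{Endo-permutation modules over $p$-groups, II}, Ann. of Math. (2) \textbf{108} (1978), 317--346.

\bibitem{DL1963} H. Davenport and D. J. Lewis, \emph{Homogeneous additive equations}, Proc. Roy. Soc. London Ser. A \textbf{274} (1963), 443--460.

\bibitem{DL1969} H. Davenport and D. J. Lewis, \emph{Simultaneous equations of additive type}, Philos. Trans. Roy. Soc. London Ser. A \textbf{264} (1969), 557--595.

\bibitem{Eis1980} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

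\bibitem{GT2012} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem{JLPT1992} F. Jaeger, N. Linial, C. Payan and M. Tarsi, \emph{Group connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow properties}, J. Combin. Theory Ser. B \textbf{56} (1992), 165--182.

\bibitem{Kee2026} P. Keevash, \emph{A proof of the Additive Basis Conjecture}, arXiv:2612.28575.

\bibitem{Kna2007a} M. P. Knapp, \emph{Diagonal equations of different degrees over $p$-adic fields}, Acta Arith. \textbf{126} (2007), 139--154.

\bibitem{Kna2007b} M. P. Knapp, \emph{On systems of diagonal forms}, J. Aust. Math. Soc. \textbf{82} (2007), 221--236.

\bibitem{LMP2008} V. F. Lev, M. E. Muzychuk and R. Pinchasi, \emph{Additive bases in abelian groups}, arXiv:0812.2613.

\bibitem{LM1983} D. J. Lewis and H. L. Montgomery, \emph{On zeros of $p$-adic forms}, Michigan Math. J. \textbf{30} (1983), 83--87.

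\bibitem{LPW1988} L. Low, J. Pitman and A. Wolff, \emph{Simultaneous diagonal congruences}, J. Number Theory \textbf{29} (1988), 31--59.

\bibitem{Oxl2011} J. Oxley, \emph{Matroid theory}, second edition, Oxford University Press, Oxford, 2011.

\bibitem{Sch1985} W. M. Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. \textbf{154} (1985), 243--296.

\bibitem{Ter1966} G. Terjanian, \emph{Un contre-exemple \`a une conjecture d'Artin}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{262} (1966), A612.

\bibitem{Woo2015} T. D. Wooley, \emph{Artin's Conjecture and systems of diagonal equations}, Forum Math. \textbf{27} (2015), 2259--2265; arXiv:1307.1396.

\bibitem{Yu2025} Y. Yu, \emph{The permanent rank of a matrix (part three): note on the Additive Basis Conjecture}, arXiv:2510.01300.

\end{thebibliography}

\end{document}
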